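# Wait-Free Search Trees and Priority Queues with Polylogarithmic Step Complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give deterministic, linearizable, wait-free implementations of sorted sets and priority queues for $p$ asynchronous processes. Keys are only compared, and the strongest primitive used is single-word compare-and-swap. Every operation on $n$ elements takes $O(\log^8 p+\log^3 p\,\log n)$ steps in the worst case. To our knowledge, all previous bounds for either object are at least linear in $p$, even the amortized ones. The construction lets the processes carry out split-and-join bulk updates together, although none of them ever waits for another.

## I. Introduction

Search trees and priority queues take logarithmic time per operation when a single process uses them. When $p$ asynchronous processes share them, the known guarantees are much weaker. If all processes insert into the same gap, or all ask for the minimum, one compare-and-swap (CAS) succeeds and the other $p-1$ are repeated. Naderibeni and Ruppert [21] removed this linear dependence on $p$ for FIFO queues and asked whether the same can be done for priority queues. To our knowledge this question has remained open, as has the corresponding one for comparison-based search trees.

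We answer both questions positively. Each of our operations finishes within $O(\log^8p+\log^3p\,\log n)$ steps of its own process, however the other processes are scheduled and even if they crash.

Our starting point is the bulk update of Akhremtsev and Sanders [3], which builds on work of Frias and Singler [13]. A batch of updates is sorted, the tree is split at separator keys, the pieces are updated independently, and the results are joined. This replaces all conflicts by a few stages of independent tasks. However, it assumes processors that move in step. In our setting, a process may wake up alone next to $p-1$ unfinished operations. It can neither wait for that batch nor afford to process it.

Our main new idea is to allow an attempt at processing a batch to fail, provided that at most half of all attempts do. The operations that fail form a new, smaller instance, so every operation succeeds within $O(\log p)$ instances.

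Section II collects the basic tools. Section III shows how to run a staged computation with few failures, and Section IV uses this to sort the keys of recent operations. Section V implements both objects for a bounded number of operations. Section VI removes this bound using bulk updates.

The result is theoretical. We have not optimized the exponents, we do not reclaim memory, and we count steps rather than hardware delays at contended words. The two objects are separate: we do not support deletion of arbitrary keys and deleteMin in the same object.

### Related Work

Herlihy's general constructions [14, 15], applied to a persistent balanced tree, give wait-free implementations with $O(p\log n)$ steps per operation. Lock-free search trees achieve amortized bounds with an additive contention term $c$, which can be as large as $p$. Ellen et al. [10] prove $O(h+c)$ for an unbalanced tree of height $h$, and Ko [20] proves $O(\log n+c)$ for a chromatic tree. For integer keys from $\{1,\dots,U\}$, Fatourou and Ruppert [12] give a wait-free trie with $O(\log U)$ steps per operation. It relies on a fixed place for every possible key and has no deleteMin.

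Polylogarithmic bounds are known for closed objects [8], counters and related aggregates [18], fetch-and-increment [11], queues [21] and, amortized, deques [6]. Jayanti [17] proved an $\Omega(\log p)$ lower bound for queues and similar objects.

Several of our tools come from this literature. Double refresh goes back to Afek, Dauber and Touitou [1]. Our snapshot trees follow [12, 18], and our logs are a variant of the ordering tree of [21]. Unsuccessful updates are linearized as in [12], and round-robin helping is from [14]. Keeping sorted blocks whose sizes are powers of two is the logarithmic method of Bentley and Saxe [7].

Executing tasks on unreliable processors is the Write-All problem of Kanellakis and Shvartsman [19]; see also [5] and, for sorting, [22]. We borrow the use of a progress tree from this work. Those algorithms bound the work until a computation is complete. We need every call to stop early and only a few calls to leave the computation incomplete.

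Bulk operations remain an active topic in parallel computing [9]. Implicit batching [2] and parallel combining [4] use them to serve concurrent calls, but there a caller waits for its batch.

## II. Preliminaries

There are $p\ge2$ processes, numbered from $0$. They communicate by read, write and CAS on single words. A *step* is one such access or one local instruction, such as a key comparison. A word holds a key, a pointer, or an integer of $O(\log p+\log m)$ bits, where $m$ is the number of operations so far. Memory is unbounded and initially contains $\bot$. New records come from a private region of each process and are never reused.

A *sorted set* supports insert$(x)$ and delete$(x)$, which report whether they changed the set. A *priority queue* supports insert$(x)$ and deleteMin. We make its keys distinct by appending an identifier of the inserting operation. Both objects support the queries search, predecessor, rank and select, where rank$(x)$ is the number of elements $\le x$. An implementation is *linearizable* [16] if every operation appears to take effect at one instant between its invocation and its response.

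Throughout, $G$ is the smallest power of two with $G\ge 8p^2$, and $\lambda=\log_2G=\Theta(\log p)$. All arrays below lie at addresses computed from their indices, so they need no initialization.

*a) Persistent Trees:* We use AVL trees with subtree sizes and path copying. Insert, rank, split and join take logarithmic time and leave their inputs unchanged.

*b) Snapshot Trees:* A snapshot tree is a fixed balanced binary tree with $G^{O(1)}$ leaves. Each leaf is initially empty and receives at most one value, possibly several times.

Each inner node points to an immutable *version* of its subtree. A version consists of versions of the two children and a constant-size summary computed from them, such as the number of nonempty leaves. The pointer $\bot$ represents an empty subtree. Reading the root thus yields a snapshot of all leaves.

To *refresh* a node, a process reads its pointer, then reads its children, builds a new version, and tries to install it by CAS. The procedure Set writes a leaf and refreshes every ancestor twice, from the bottom up. This takes $O(\lambda)$ steps.

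Versions only grow, because a successful refresh reads the children after the previous version was installed. Moreover, the leaf is in the root version when Set returns. Indeed, suppose both refreshes of a node fail. The refresh that defeated the second one replaced a pointer installed after the first one began. It therefore read the children after the leaf had reached one of them.

*c) Histories:* A *growing array* has $O(G)$ slots that are filled from left to right by CAS. Binary search finds its length in $O(\lambda)$ steps. The length grows by one at a time, so the result was correct at some instant of the search.

A *history* is a growing array whose entries are computed from some shared *inputs*. In one *attempt*, a process finds the last entry, then reads the inputs, computes a new entry, and tries to CAS it into the next slot. An entry may be marked *final*. The history is then *closed*, and further attempts do nothing. The procedure Advance makes two attempts. We have:

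- **(H1)** The inputs of an entry are read after the previous entry was written.
- **(H2)** When Advance returns, the history is closed or has an entry whose inputs were read after this call began.

For (H2), let the first attempt find length $j$. Slot $j+1$ is then filled during the call. After the second attempt, the history is closed or slot $j+2$ is full, and (H1) applies to that slot.

*d) Logs:* A *log* supports up to $G$ calls of Append. It numbers the appended values with consecutive *tickets* $1,2,\dots$.

It consists of a snapshot tree with $G$ leaves per process and a history whose entries are root versions of this tree. Append sets an unused leaf of the caller and calls Advance. Leaves are ordered by the first entry that contains them, with ties broken from left to right. A ticket is a position in this order. The *length* of the log is the number of nonempty leaves in its last entry.

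To find the ticket of a leaf, we binary search for the first entry that contains the leaf. We then descend in that version and the preceding one together, subtracting their counts. This takes $O(\lambda^2)$ steps, and so does Append. To find the value with a given ticket, we binary search on the sizes of the entries and descend in the same way, in $O(\lambda)$ steps.

Several calls may also append the same value at the same agreed leaf. They then obtain the same ticket.

## III. Cooperative Jobs

A *job* is a sequence of stages. Stage $s$ consists of $k_s\le G+1$ tasks, each taking at most $\tau_s$ steps. A task may be executed several times, also concurrently. It may only be started when every task of the preceding stages has been completed at least once.

Processes work on a job by calling Help, which either *succeeds* or *fails*. Success means that every task of the job has been completed.

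**Theorem 1.** *Choose a positive integer $c_s$ for every stage, and suppose that Help is called at most $G$ times. Then Help can be implemented so that each call takes*
$$O\Big(\sum_s\lambda^2\big(\lambda^2+c_s(\lambda+\tau_s)\big)\Big)$$
*steps and at most $\sum_s 2k_s/c_s$ calls fail.*

Note that the number of failures depends neither on the schedule nor on the number of callers that have stalled.

A call goes through the stages in order. Fix a stage and write $c=c_s$. The stage has a snapshot tree with one leaf per task, and a process sets that leaf after completing the task.

The stage is divided into *epochs*. Each epoch has a fixed version of the tree, and its *list* consists of the tasks missing from that version. The first epoch has the empty version. A call visits the epochs in order and leaves the stage when it reaches an empty list.

An epoch with a list of $k\ge1$ tasks has $R=3\lambda$ logs $F_1,\dots,F_R$. A call does the following.

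1. It makes $R$ *passes*. In pass $r$ it obtains a ticket $t$ from $F_r$. It then executes the tasks at list positions $(t-1)c,\dots,tc-1$, taken modulo $k$, and sets their leaves.
2. It reads the root version. If more than $k/2$ tasks are missing, the call fails. Otherwise it proposes this version for the next epoch by CAS, and continues with whichever version won.

**Lemma 1.** *Fewer than $k/c$ calls fail in an epoch whose list has $k$ tasks.*

*Proof.* Consider the moment at which $\lceil k/c\rceil$ calls have completed all passes. If it never occurs, there is nothing to prove. We show that at most $k/2$ tasks are missing at this moment. Then only the first $\lceil k/c\rceil-1$ calls to complete their passes can fail.

Let $N_r$ be the length of $F_r$ at this moment, and let $N_{R+1}=\lceil k/c\rceil$. At least $N_{r+1}$ calls have completed pass $r$, so
$$G\ge N_1\ge\dots\ge N_{R+1}\ge1 .$$
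Since $(4/3)^R>G$, there is an $r\le R$ with $N_{r+1}\ge\frac34N_r$.

The tickets of pass $r$ account for $cN_r\ge k$ consecutive positions. Every task of the list occupies at least $\lfloor cN_r/k\rfloor\ge cN_r/(2k)$ of them. If a task is missing, all its positions belong to calls that have not completed pass $r$. These calls hold at most $cN_r/4$ positions. Hence at most $k/2$ tasks are missing. ∎

The list lengths at least halve from one epoch to the next. Stage $s$ therefore has $O(\lambda)$ epochs and at most $2k_s/c_s$ failures. A list position is located in $O(\lambda)$ steps using the counts in the version, so a pass takes $O(\lambda^2+c_s(\lambda+\tau_s))$ steps. This proves Theorem 1.

*Sorting as a Job:* The first $k\le G$ keys of a log can be sorted in $1+\lceil\log_2k\rceil$ stages of $k$ tasks each. Ties are broken by ticket. In the first stage, task $t$ copies key $t$, which forms a run of length one. Every further stage merges pairs of runs into a new array. Task $t$ finds the new position of key $t$ by binary search in the other run, writes the key there, and records the position. A task takes $O(\lambda)$ steps, and repeated executions write the same values.

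## IV. Sorting Pending Keys

We now build a *catalogue* that gives every recently updated key a place in some sorted array.

The catalogue consists of *cells*. A cell has a key and a growing array, whose slots will hold the operations that change the membership of this key. For a cell $z$ of length at least $c$, we define a *weight* $w(z,c)$. It is $0$ if $c$ is even. If $c$ is odd, it is $+1$ when the first slot holds an insertion and $-1$ when it holds a deletion.

There are three procedures:

- Register$(x)$ creates one or more cells with key $x$.
- Publish$(z,c)$ announces that cell $z$ has reached length $c$. It is only called when this is true, and it does nothing for $c=0$.
- View returns an immutable *view*. A view *covers* some cells and *shows* a number for each of them.

**Theorem 2.** *Suppose that Register is called at most $G$ times. Then Register takes $O(\lambda^8)$ steps, and Publish and View take $O(\lambda^2)$ steps. A view lists its cells in $O(\lambda^2)$ sorted arrays. For any $x$, it yields in $O(\lambda^3)$ steps the sum of $w(z,c)$ over its cells $z$ with key $\le x$, where $c$ is the number shown for $z$. Moreover:*

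1. *A view started after Register$(x)$ has returned covers a cell with key $x$.*
2. *A view started after Publish$(z,c)$ has returned shows at least $c$ for $z$, if it covers $z$.*
3. *A view started after another view was completed covers all cells of the earlier one and shows numbers that are at least as large.*
4. *A shown number is at most the length of the cell when the view is completed.*

### A. Registering a Key

The catalogue has *levels* $1,\dots,\lambda+1$. Each level has a log of keys and one cell per ticket.

A *block* is an interval of tickets of the form $(a2^i,(a+1)2^i]$ on one level. The *blocks of* $[1,t]$ are the maximal blocks contained in $[1,t]$. There are at most $\lambda+1$ of them, and they partition $[1,t]$.

Every block has a job. It sorts the keys of the block and then runs one *publishing stage*. The task for cell $z$ in this stage reads the length $c$ of $z$ and calls Publish$(z,c)$. The block is *ready* when all tasks of its job have been completed. All stages use $c_s=4(\lambda+2)^2$.

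Each level also has a *frontier*. This is the index of the rightmost nonempty leaf in a snapshot tree with $G$ leaves, or $0$ if there is none.

Register$(x)$ starts on level $1$. On each level it appends $x$ to the log, obtains a ticket $t$, and calls Help once for every block of $[1,t]$. If all these calls succeed, it sets leaf $t$ of the frontier tree and returns. Otherwise it moves to the next level.

**Lemma 2.** *Every call of Register returns on one of the levels $1,\dots,\lambda+1$.*

*Proof.* Fix a moment and a level, and let $N$ be the length of its log. Help has only been called for blocks inside $[1,N]$. For each $i\le\lambda$, at most $N/2^i$ such blocks have size $2^i$. Each of them has at most $\lambda+2$ stages of $2^i$ tasks. By Theorem 1, the number of failures on this level is at most
$$(\lambda+1)(\lambda+2)\cdot\frac{2N}{4(\lambda+2)^2}\le\frac N2 .$$
Hence at most half of the calls that have entered a level have moved on. At most $G/2^{\lambda+1}<1$ calls move on from level $\lambda+1$. ∎

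### B. Publishing and Taking Views

Every block has a snapshot tree. For each position of its sorted array, this tree has a subtree with $G$ leaves. Leaf $c$ in the subtree of cell $z$ may receive the value $(c,w(z,c))$.

Within such a subtree, the summary is the rightmost nonempty leaf. It gives the number shown for $z$ and its weight, both $0$ if there is no such leaf. Above these subtrees, the summary is the sum of the weights.

Publish$(z,c)$ visits the $\lambda+1$ blocks that contain $z$, *from the largest to the smallest*. If the last sorting stage of a block has recorded the position of $z$, it sets leaf $c$ for that position. Otherwise it skips the block.

View does the following on every level. It reads the frontier $f$ and then reads the root versions of the blocks of $[1,f]$. These blocks are ready, because the call that set the frontier to $f$ succeeded on all of them. The view covers their cells.

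**Lemma 3.** *Suppose that Publish$(z,c)$ has finished its visit to block $B$. Then every root version of $B$ that is read afterwards, at a time when $B$ is ready, shows at least $c$ for $z$.*

*Proof.* This is clear if the visit set the leaf. Otherwise the sorting of $B$ was incomplete at a time when $z$ already had length at least $c$. Every execution of the task for $z$ in the publishing stage of $B$ starts after that time. It reads a length $c'\ge c$, and its call of Publish finds the position of $z$ in $B$ and sets leaf $c'$. One such execution is complete when $B$ is ready. ∎

Claims 1 and 4 of Theorem 2 are immediate, and Claim 2 follows from Lemma 3.

For Claim 3, note that frontiers only grow. So if the earlier view covers $z$ by block $B$, the later view covers it by a block $B'\supseteq B$. If $B'=B$, we use that versions only grow. Otherwise let the earlier view show $c>0$ for $z$. The corresponding leaf of $B$ was written by a call Publish$(z,c)$, which had already finished its visit to the larger block $B'$. Lemma 3 applies.

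Publish and View take $O(\lambda^2)$ steps, and a prefix sum takes $O(\lambda)$ steps per block. The job of a block has $O(\lambda)$ stages with $\tau_s=O(\lambda)$ and one stage with $\tau_s=O(\lambda^2)$. By Theorem 1, Help takes $O(\lambda^6)$ steps. Register calls Help $O(\lambda^2)$ times. This proves Theorem 2.

## V. Operations within a Generation

The execution is divided into *generations* $0,1,\dots$. A shared variable *cur* holds the number of the current one. Generation $g$ starts with a set $S_g$, where $S_0=\emptyset$. While it runs, a persistent tree $T_g$ for $S_g$ is built in the background.

Every update has a shared descriptor *op*. Any process may call Apply$_g$(*op*), which returns either the response of *op* or the answer *closed*. The procedure Close$(g)$ ends the generation. Section VI will ensure the following conditions.

- **(A1)** At most $G$ calls of Apply$_g$ find the generation open, and Close$(g)$ is called at most $G$ times.
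- **(A2)** Both procedures are called only when *cur* $\ge g$, and Close$(g)$ only when $T_g$ is complete. The variable *cur* moves from $g$ to $g+1$ only after generation $g$ is closed.
- **(A3)** Apply$_g$(*op*) is called only after *op* was invoked, and *cur* $\le g$ held at that invocation.

In this section, $n$ is an upper bound on the sizes of the sets involved.

**Theorem 3.** *Apply$_g$ and Close$(g)$ take $O(\lambda^8+\lambda^3\log n)$ steps. There is a set of* accepted *operations with the following properties.*

1. *For an accepted operation, all calls of Apply$_g$ return the same response. For any other operation, all calls return* closed, *and only after the generation is closed.*
2. *The accepted operations can be linearized while cur $=g$, starting from $S_g$ and ending with $S_{g+1}$. Each takes effect after its invocation and before any call of Apply$_g$ returns for it.*

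The generation has its own catalogue, a *flag*, and a history $H_g$. A priority queue also has a log of deleteMin requests.

Entry $0$ of $H_g$ is implicit. It contains the empty view and counts as written when *cur* becomes $g$. The inputs of every later entry are read in this order: the flag, a view, the length of the request log, and the length of the level-1 log of the catalogue. The entry is final if the flag was set.

Close$(g)$ sets the flag and calls Advance, which closes $H_g$ by (H2). The generation is *closed* when $H_g$ is.

### A. Insertions and Deletions

By (H1) and Theorem 2, the views in $H_g$ only grow. Consider the first entry that covers some cell with key $x$. Among the cells with key $x$ that it covers, the one with the smallest pair (level, ticket) is the *home* of $x$.

A home never changes once it exists. It can be found in $O(\lambda^4)$ steps by binary search over the entries. Only homes will have filled slots.

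Let $c_j(x)$ be the number that entry $j$ shows for the home of $x$, or $0$ if it does not cover one. This number is nondecreasing in $j$. Let $I_j$ be the set obtained from $S_g$ by toggling the membership of every key $x$ exactly $c_j(x)$ times.

For an insertion or deletion of $x$, Apply$_g$(*op*) uses a field *seen* of the descriptor. Each generation in which *op* is tried has its own such field.

1. If $H_g$ is closed, go to 5.
2. Call Register$(x)$ and Advance$(H_g)$. Find the home $z$ of $x$. If there is none, go to 5.
3. Read the length of $z$ and try to CAS it into *seen*. If *seen* $=$ *abort*, go to 5. Otherwise let $c=$ *seen*. If *op* would change the set obtained from $S_g$ by toggling $x$ exactly $c$ times, its *target* is $c+1$; try to CAS *op* into slot $c+1$ of $z$. If not, its target is $c$.
4. Call Publish$(z,\text{target})$ and Advance$(H_g)$.
5. Try to CAS *abort* into *seen*. Then read the last entry $j$. If *seen* is a number and $c_j(x)$ is at least the target, return whether *op* occupies slot *seen* $+\,1$ of the home of $x$. Otherwise return *closed*.

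Every CAS here expects $\bot$. We call *op* *accepted* if *seen* receives a number and some entry $j$ has $c_j(x)$ at least the target.

**Lemma 4.** *Both properties of Theorem 3 hold for insertions and deletions. After the operations linearized at entry $j$, the sorted set equals $I_j$.*

*Proof.* A jump to line 5 happens only if $H_g$ is closed. For line 2, this follows from Theorem 2 and (H2). For line 3, it holds because *abort* is only installed after a jump from line 1 or 2.

Suppose that the entry read in line 5 is not final. Then the call has executed line 4, and the target has been reached by Theorem 2 and (H2). If the entry is final, the outcome depends only on this entry and on *seen*, and neither changes again. When the target is $c+1$ and has been reached, slot $c+1$ is full, so the response is also fixed. When the target is $c$, the response is always false. This proves the first property.

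For the second property, consider the moment when entry $j\ge1$ is written. For every key $x$, we linearize at this moment the operations in slots $c_{j-1}(x)+1,\dots,c_j(x)$ of its home, in this order. These slots are full by Claim 4 of Theorem 2. Each of these operations has been invoked, is accepted, toggles $x$, and returns true. Together they turn $I_{j-1}$ into $I_j$.

Every other accepted operation returns false. Let $t$ be its target. By line 3, the operation has no effect on a set in which $x$ has been toggled exactly $t$ times. Let $j$ be the first entry with $c_j(x)\ge t$.

If entry $j$ is written after the invocation, we linearize the operation at that moment, directly after the $t$-th toggle of $x$. For $t=0$ we have $j=0$, and no toggle precedes it.

Otherwise we linearize it at its invocation. At that time *cur* $=g$, by (A3) and because entry $j$ exists. The key $x$ has then been toggled at least $t$ times. It has been toggled at most *seen* $\le t$ times, because *seen* is a length that was read later. So the response is correct.

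In all cases, a call returns the response only after reading an entry that reaches the target. ∎

### B. Deleting Minima

In a priority queue, insertions are handled as above. Since all keys are distinct, $I_j$ consists of $S_g$ and all keys inserted up to entry $j$. Removals are recorded only in the history.

Let $d_j$ be the length of the request log stored in entry $j$, with $d_0=0$. After the insertions of entry $j$, we linearize the requests with tickets $d_{j-1}+1,\dots,d_j$ in ticket order. Let $Q_j$ be the set of keys removed by entries $1,\dots,j$. Then entry $j$ removes the smallest $d_j-d_{j-1}$ keys of $I_j\setminus Q_{j-1}$, or all of them if there are fewer.

The entry stores $D_j=|Q_j|$ and the largest key $\theta_j$ that it removes, with $\theta_j=-\infty$ if it removes none. It also stores $\theta_1,\dots,\theta_j$ in a persistent tree ordered by index, with subtree maxima. These fields are computed with one rank query for the size of $I_j\setminus Q_{j-1}$, one select query, and one tree insertion.

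For deleteMin, Apply$_g$(*op*) works as follows.

1. If $H_g$ is closed, go to 3.
2. Choose an unused own leaf of the request log and try to CAS its name into *seen*. Unless *seen* $=$ *abort*, append *op* at the leaf named in *seen* and call Advance$(H_g)$.
3. Try to CAS *abort* into *seen*. Read the last entry $j$, and then look up the ticket $t$ of the leaf named in *seen*. If there is no such ticket, or if $t>d_j$, return *closed*. Otherwise find the first entry $i$ with $d_i\ge t$. Return the key of rank $t-d_{i-1}$ in $I_i\setminus Q_{i-1}$, or *empty* if there is none.

The operation is *accepted* if it obtains a ticket that is at most some $d_j$.

If the entry read in line 3 is not final, the call has appended *op*, and (H2) gives $t\le d_j$. If the entry is final and the leaf has no ticket yet, any ticket it gets later exceeds $d_j$. Hence all calls agree.

Each operation has at most one ticket, and each ticket belongs to one operation. Entry $i$ is written after the operation was appended and before the response is returned. Thus both properties of Theorem 3 also hold for priority queues.

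### C. Queries

For a sorted set, put $Q_j=\emptyset$ and $\theta_j=-\infty$. For both objects, the contents after entry $j$ are $I_j\setminus Q_j$. For the final entry, this set is $S_{g+1}$.

**Lemma 5.** *For the sets $I_j\setminus Q_j$ and $I_j\setminus Q_{j-1}$, rank and search take $O(\lambda^3+\log n)$ steps. Select and predecessor take $O(\lambda^6+\lambda^3\log n)$ steps.*

*Proof.* Write $A(x)$ for the number of keys $\le x$ in a set $A$. By the definition of the weights, $I_j(x)$ equals $S_g(x)$ plus the prefix sum at $x$ in the view of entry $j$.

To compute $Q_j(x)$, find the last entry $i\le j$ with $\theta_i>x$. This takes $O(\lambda)$ steps in the tree of thresholds. If there is no such entry, then $Q_j(x)=D_j$. Otherwise all keys $\le x$ of $I_i$ have been removed after entry $i$, and entries $i+1,\dots,j$ remove only keys $\le x$. Therefore
$$Q_j(x)=I_i(x)+D_j-D_i .$$

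For $g\ge1$, we obtain $S_g(x)$ by applying the same formulas to the final entry of generation $g-1$. There we read $S_{g-1}(x)$ from $T_{g-1}$, which is complete by (A2). So a rank query needs one rank query in $T_{g-1}$ and $O(\lambda^3)$ further steps. The same computation for a key infinitesimally below $x$ counts the keys $<x$, which gives search.

The key of rank $r$ is the smallest $x$ with rank$(x)\ge r$. It occurs in $T_{g-1}$ or in one of $O(\lambda^2)$ sorted arrays, namely those of entry $j$ and of the final entry of generation $g-1$. We binary search each of these sources and take the smallest result.

The arrays require $O(\lambda^3)$ rank queries in total. The descent in $T_{g-1}$ requires $O(\log n)$ rank queries. Each of the latter costs only $O(\lambda^3)$, because the rank within $T_{g-1}$ is known from the descent. Predecessor is a rank query followed by a select query. ∎

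Computing an entry of $H_g$ thus takes $O(\lambda^6+\lambda^3\log n)$ steps. Together with Theorem 2, this gives the step bound. By (A1), all logs and growing arrays stay within their capacities. This proves Theorem 3.

## VI. Bulk Updates

It remains to build the trees $T_g$ and to decide when a generation ends.

**Theorem 4.** *Sorted sets and priority queues have deterministic, linearizable, wait-free implementations for $p$ processes from read, write and single-word CAS. Let $n$ be the largest size of the object during an operation. Then, in the worst case:*

- *insert, delete and deleteMin take $O(\log^8p+\log^3p\,\log n)$ steps;*
- *select and predecessor take $O(\log^6p+\log^3p\,\log n)$ steps;*
- *search and rank take $O(\log^3p+\log n)$ steps.*

Note that these bounds do not depend on the number of earlier operations.

### A. Building the Next Tree

The tree $T_0$ is empty, and its job $B_0$ has no stages. For $g\ge1$, the job $B_g$ computes $T_g$ from $T_{g-1}$ and the final entry of $H_{g-1}$. It is the bulk update of [3], with every updated key as a separator and with pairwise joins.

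*a) Selecting the Separators:* Let $k\le G$ be the length of the level-1 log recorded in the final entry. This length was read after the view, so the first $k$ keys of that log include every key toggled in generation $g-1$. We sort them into $x_1\le\dots\le x_k$, and put $x_0=-\infty$ and $x_{k+1}=\infty$.

*b) Split and Update Phase:* Let $\theta$ be the largest threshold $\theta_j$ of generation $g-1$. A key that is not a separator belongs to $S_g$ exactly if it belongs to $S_{g-1}$ and exceeds $\theta$.

There is one task for each $i=0,\dots,k$. If $x_i=x_{i+1}$, it produces the empty tree. Otherwise it uses two splits to extract the keys of $T_{g-1}$ that are greater than $\max(x_i,\theta)$ and less than $x_{i+1}$. It adds $x_i$ if $i\ge1$ and $x_i\in S_g$, which it tests by Lemma 5.

*c) Join Phase:* In $O(\lambda)$ further stages, neighboring trees are joined in pairs. The result is $T_g$.

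In the last two phases, a task builds its tree in new records and installs the root in its output word by CAS. Repeated executions are therefore harmless.

We use $c_s=16(\lambda+1)$ in the at most $\lambda+1$ sorting stages. The remaining stages have at most $3G$ tasks in total, and we use $c_s=48$ for them. By Theorem 1, Help$(B_g)$ takes $O(\lambda^5+\lambda^3\log n)$ steps and fails at most $G/8+G/8=G/4$ times.

### B. Changing Generations

The descriptor of an update has two further fields, *gen* and *result*. Each process announces its current update in a shared array. An update is tried in at most two generations, by the following procedure.

**Execute(*op*):**

1. Read *cur* and try to CAS this value into *op.gen*. Let $g=$ *op.gen*.
2. Call Apply$_g$(*op*). If it returns *closed*, try to CAS *cur* from $g$ to $g+1$, and call Apply$_{g+1}$(*op*).
3. Write the last answer to *op.result*.

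Process $i$ performs an update as follows.

**Update(*op*):**

1. Write *op* to *announce*$[i]$.
2. Read $g=$ *cur*. Let $r$ be the number of earlier updates of process $i$ that read the same value in this line.
3. Read *op′* $=$ *announce*$[r\bmod p]$. If *op′* $\ne\bot$ and *op′.result* $=\bot$, call Execute(*op′*).
4. Call Help$(B_g)$. If it succeeds and $r\ge p-1$, call Close$(g)$ and try to CAS *cur* from $g$ to $g+1$.
5. Call Execute(*op*) and return *op.result*.

We call an update that reads $g$ in line 2 a *$g$-round*. Conditions (A2) and (A3) follow directly from the code. For (A3), note that *op.gen* is a value of *cur* that was read after *op* was announced.

**Lemma 6.** *Condition (A1) holds, and Help$(B_g)$ is called at most $G$ times.*

*Proof.* Consider any moment up to which there have been at most $G$ $g$-rounds, so that Theorem 1 applies to $B_g$.

At most $p(p-1)$ of these rounds have $r<p-1$, and Help has failed in at most $G/4$ of them. Any other $g$-round is still running or has ended with *cur* $>g$. So each process has at most one such round. The total is at most $p^2+G/4<G$, and hence the limit $G$ is never reached. This also bounds the calls of Help$(B_g)$ and Close$(g)$.

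A call of Apply$_g$ that finds the generation open does so while *cur* $=g$. It belongs to a $g$-round or to an older round that was running when *cur* became $g$. There are at most $p$ such older rounds. Each round calls Apply$_g$ at most twice, and $2(p^2+G/4+p)\le G$. ∎

**Lemma 7.** *Let op.gen $=g$. Then op.result is written before the flag of generation $g+1$ is set, and no call of Execute(op) ends with the answer* closed.

*Proof.* Consider the first process to set this flag. It has completed line 3 in $(g+1)$-rounds with $r=0,\dots,p-1$. In one of them it read the announcement of the owner of *op*. This happened after *cur* reached $g+1$, and therefore after *op* was announced.

If *op* had been replaced or already had a result, some call of Execute(*op*) had written *op.result*. Otherwise the process ran Execute(*op*) itself. This proves the first claim.

The first call to write *op.result* thus does so while generation $g+1$ is not closed. By Theorem 3 it obtained a response, so *op* is accepted in generation $g$ or $g+1$. All other calls obtain the same response. ∎

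*a) Linearizability:* Apply$_{g+1}$(*op*) with $g=$ *op.gen* is only called if *op* is not accepted in generation $g$. So every update is accepted at most once, and every completed update exactly once. We concatenate the linearizations of Theorem 3 over all generations.

A query reads $g=$ *cur*, finds the last entry of $H_g$, and answers from it by Lemma 5. This entry was the last one at some instant during the query. If *cur* $=g$ at that instant, we linearize the query there. Otherwise the entry is final, and we linearize the query just before *cur* was raised to $g+1$. That moment also lies within the query.

*b) Step Complexity:* An update makes at most four calls of Apply, one call of Help$(B_g)$, and at most one call of Close. It remains to bound the sizes of the trees they access.

If line 3 finds *op′.result* $=\bot$, then *cur* $\le$ *op′.gen* $+\,1$ at that moment, by Lemma 7. Hence every generation that an operation accesses is within a constant distance of one that is current during the operation.

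By (A1), a generation accepts at most $G$ updates. All accessed trees therefore have at most $n+O(G)$ keys, and their height is $O(\log n+\lambda)$. The bounds now follow from Theorem 3, Lemma 5 and the cost of Help$(B_g)$. This proves Theorem 4.

## References

[1] Y. Afek, D. Dauber, D. Touitou. Wait-free made fast. STOC 1995.

[2] K. Agrawal, J. T. Fineman, K. Lu, B. Sheridan, J. Sukha, R. Utterback. Provably good scheduling for parallel programs that use data structures through implicit batching. SPAA 2014.

[3] Y. Akhremtsev, P. Sanders. Fast parallel operations on search trees. arXiv:1510.05433, 2015.

[4] V. Aksenov, P. Kuznetsov, A. Shalyto. Parallel combining: benefits of explicit synchronization. OPODIS 2018.

[5] D. Alistarh, M. A. Bender, S. Gilbert, R. Guerraoui. How to allocate tasks asynchronously. FOCS 2012.

[6] S. M. Asbell, E. Ruppert. A wait-free deque with polylogarithmic step complexity. OPODIS 2023.

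[7] J. L. Bentley, J. B. Saxe. Decomposable searching problems I: static-to-dynamic transformation. J. Algorithms 1(4), 1980.

[8] T. D. Chandra, P. Jayanti, K. Tan. A polylog time wait-free construction for closed objects. PODC 1998.

[9] Q. De Man, L. Dhulipala. Fast and theoretically-efficient batch-parallel link-cut trees, Euler tour trees, and treaps. arXiv:2609.14746, 2026.

[10] F. Ellen, P. Fatourou, J. Helga, E. Ruppert. The amortized complexity of non-blocking binary search trees. PODC 2014.

[11] F. Ellen, P. Woelfel. An optimal implementation of fetch-and-increment. DISC 2013.

[12] P. Fatourou, E. Ruppert. Lock-free augmented trees. DISC 2024.

[13] L. Frias, J. Singler. Parallelization of bulk operations for STL dictionaries. Euro-Par Workshops 2007.

[14] M. Herlihy. Wait-free synchronization. ACM TOPLAS 13(1), 1991.

[15] M. Herlihy. A methodology for implementing highly concurrent data objects. ACM TOPLAS 15(5), 1993.

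[16] M. Herlihy, J. M. Wing. Linearizability: a correctness condition for concurrent objects. ACM TOPLAS 12(3), 1990.

[17] P. Jayanti. A time complexity lower bound for randomized implementations of some shared objects. PODC 1998.

[18] P. Jayanti. f-arrays: implementation and applications. PODC 2002.

[19] P. C. Kanellakis, A. A. Shvartsman. Efficient parallel algorithms can be made robust. Distributed Computing 5(4), 1992.

[20] J. Ko. The amortized analysis of a non-blocking chromatic tree. Theoretical Computer Science 840, 2020.

[21] H. Naderibeni, E. Ruppert. A wait-free queue with polylogarithmic step complexity. PODC 2023.

[22] N. Shavit, E. Upfal, A. Zemach. A wait-free sorting algorithm. PODC 1997.
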